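\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\rbar}{\overline{r}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\WD}{WD}
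\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\begin{document}
\title{Serre weights for division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider mod $p$ automorphic forms on a definite unitary group of rank $n$ which is the unit group of a central division algebra at every place above an odd prime $p$. Under a Taylor--Wiles hypothesis, we prove that the weights of a modular Galois representation are exactly those predicted by the existence of local lifts of discrete series type. There is no restriction on $n$, on the ramification of $p$, on the local Galois representations, or on the weight.
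\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and let $n\ge 2$. In this paper we prove the weight part of Serre's conjecture for definite unitary groups of rank $n$ which, at each place above $p$, are the unit group of a central division algebra.

The corresponding problem for quaternion algebras over totally real fields was studied by Gee and Savitt \cite{GS}. They attached to an irreducible modular $\rhobar$ a set $W^?(\rhobar)$, defined by the existence of local lifts of tame discrete series type, which contains the set $W(\rhobar)$ of modular weights. Their main theorem says that, under a Taylor--Wiles hypothesis, an element of $W^?(\rhobar)$ is modular if none of its components factors through the norm. The ordinary lifts needed for the other weights were later constructed in \cite{BGGb}; see \cite{EGPZ} and \cite{CW} for more recent work in dimension two. Gee--Geraghty \cite{GG} related $W^?$ to the Breuil--M\'ezard conjecture, and Dotto \cite{Dot} showed that this conjecture for $\GL_n$ implies its analogue for division algebras of degree $n$.

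For $n>2$, the method of \cite{GS} can be combined with \cite{BGGT} when the local lifts are potentially diagonalizable. For the potentially crystalline lifts that arise here, this is known if $n=3$ and $p\ge5$, by Bartlett--Le Hung--Levin \cite{BLL}, and if $p$ is unramified and the type is sufficiently generic, by Le--Le Hung--Levin--Morra \cite{LLLM}. As far as we know, these are the only general cases available. They do not include any weight with fewer than $n$ Frobenius conjugates, because the lifts attached to such a weight have nonzero monodromy. When $n$ is composite these lifts need not be ordinary either.

Our main result is Theorem \ref{thm:main}. Let $F$ be a CM field, let $G$ be a unitary group as in section \ref{sec:notation}, and let $\rbar:G_F\to\GL_2(\Fpbar)$, or more generally $\rbar:G_F\to\GL_n(\Fpbar)$, be modular for $G$. Assume that $\zeta_p\notin F$ and that $\rbar(G_{F(\zeta_p)})$ is adequate; for $p\ge 2n+2$ the latter just means that $\rbar|_{G_{F(\zeta_p)}}$ is irreducible. We prove that
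\[W(\rbar)=W^?(\rbar).\]
In particular $W(\rbar)$ is a product of local sets, each depending only on the restriction of $\rbar$ to one decomposition group. These restrictions are arbitrary, $p$ may ramify in $F$ or divide $n$, and there are no exceptional weights. We do not remove the Taylor--Wiles hypothesis, and we do not give a combinatorial list of the elements of $W^?(\rbar)$, as \cite{GS} does for semisimple local representations of dimension two.

As in \cite{GS}, the problem is to construct an automorphic lift of a given type, and we use the method of Khare--Wintenberger in the form of \cite{Gee}. Since the mod $p$ representation theory of a division algebra is so simple, it is easy to find an automorphic lift with the correct type and monodromy, but with widely spaced Hodge--Tate weights. Harris's tensor product trick, as used in \cite{BGGT}, corrects the weights. We are then left with a local question: do two semistable representations with Hodge--Tate weights $0,\dots,n-1$ and the same Weil--Deligne representation lie on the same component of a deformation space after a finite extension?

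We answer this in two steps. We first replace Hodge filtrations by arbitrary $B_\dR^+$-lattices, that is, by Hodge--Pink structures (cf.\ \cite{GL}). Colmez's theorem that $\Qpbar$ is dense in $B_\dR^+$ lets us approximate a family of lattices by a family of filtrations over a finite extension, so nothing is lost. We then construct families of lattices from Breuil--Kisin modules, which no longer have to satisfy a monodromy condition. This makes it possible to follow Kisin's strategy for Barsotti--Tate representations \cite{Kis09}, using local models and chains of rational curves. The additional point is to keep the crystalline Frobenius fixed throughout, so that the monodromy operator can be carried along.

The paper is organised as follows. Section \ref{sec:notation} sets up the automorphic forms, and section \ref{sec:types} translates weights into lifts and defines $W^?(\rbar)$. The two local steps occupy sections \ref{sec:lattices} and \ref{sec:kisin}. The main theorem is proved in section \ref{sec:main}.

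\section{Notation and assumptions}\label{sec:notation}

Fix an isomorphism $\Qpbar\cong\mathbb{C}$. We write $E\subset\Qpbar$ for a finite extension of $\Q_p$, with integers $\OO$, uniformiser $\varpi$ and residue field $\F$, and we enlarge it whenever necessary. We follow the conventions of \cite{BGGT}; in particular the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. An $n$-dimensional de Rham representation has \emph{weight zero} if its Hodge--Tate weights are $0,\dots,n-1$ at every embedding.

For an irreducible representation $\tau$ of a local Weil group, $\Sp_m(\tau)$ is the indecomposable Weil--Deligne representation on $\bigoplus_{i=0}^{m-1}\tau|\cdot|^i$. A local Galois representation is \emph{discrete} if its Weil--Deligne representation has this form.

Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$. A regular algebraic conjugate self-dual cuspidal representation $\Pi$ of $\GL_n(\A_F)$ has a Galois representation $r(\Pi)$, de Rham above $p$, with $r(\Pi)^c\cong r(\Pi)^\vee\epsilon^{1-n}$. At every finite place $w$ its Weil--Deligne representation is pure, with Frobenius semisimplification $\rec(\Pi_w|\det|^{(1-n)/2})$ (\cite[Thm.~2.1.1]{BGGT}, \cite{Car}). We call the representations $r(\Pi)$ \emph{automorphic}.

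Assume that $F^+\ne\Q$; this is only used in quoting base change. Let $\Sigma$ be a finite set of places of $F^+$ which split in $F$, containing all places above $p$. For each split place $v$ choose a place $\tilde v$ of $F$ above it. Let $B$ be a central simple $F$-algebra of degree $n$ which is a division algebra at the places above $\Sigma$ and is split elsewhere. Let $G/F^+$ be the unitary group of an involution of the second kind on $B$. As in \cite[\S3.3]{CHT}, we take $G$ to be compact at infinity and quasi-split at the finite places outside $\Sigma$. For $v\in\Sigma$ we have $G(F_v^+)\cong D_v^\times$, where $D_v=B_{\tilde v}$.

We use base change and descent for $G$ in the following form (\cite{Clo}, \cite{CL}, \cite{HL}; see \cite[Prop.~3.3.4]{CHT}).
\begin{itemize}
\item An automorphic representation $\pi$ of $G$ has an associated Galois representation $r(\pi)$. If this is irreducible, then $r(\pi)=r(\Pi)$ for a cuspidal $\Pi$ of the same weight as $\pi$, with $\Pi_{\tilde v}=\JL(\pi_v)$ for $v\in\Sigma$.
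\item Every $\Pi$ as above which is square-integrable at the places above $\Sigma$ is the base change of some $\pi$.
\end{itemize}

Let $U=U^pU_p\subset G(\A_{F^+}^\infty)$ be compact open, with $U_p=\prod_{v|p}\OO_{D_v}^\times$, and small enough that $G(F^+)\cap gUg^{-1}=1$ for all $g$. For an $\OO[U_p]$-module $W$, let $S(U,W)$ be the module of functions $f:G(F^+)\backslash G(\A^\infty_{F^+})\to W$ with $f(gu)=u_p^{-1}f(g)$ for $u\in U$. It is an exact functor of $W$. A representation $\rbar:G_F\to\GL_n(\F)$ determines a maximal ideal $\m$ of the algebra of Hecke operators at almost all split places.

For $v|p$ let $k_v$ be the residue field of $F_{\tilde v}$, of order $q_v$, and let $l_v$ be that of $D_v$, so that $[l_v:k_v]=n$. The kernel of $\OO_{D_v}^\times\to l_v^\times$ is pro-$p$. The irreducible mod $p$ representations of $U_p$ are therefore the characters $\chi=\otimes_{v|p}\chi_v$ with $\chi_v:l_v^\times\to\Fpbar^\times$. We call these \emph{weights}.

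\begin{defn}
An absolutely irreducible $\rbar$ is \emph{modular of weight $\chi$} if $S(U,\chi^{-1})_\m\neq0$ for some $U$. We write $W(\rbar)$ for the set of such $\chi$, and call $\rbar$ \emph{modular} if this set is nonempty.
\end{defn}

A finite subgroup $H\subset\GL_n(\Fpbar)$ is \emph{adequate} if $H^1(H,\Fpbar)$ and $H^1(H,M_n(\Fpbar)/\Fpbar)$ vanish and the semisimple elements of $H$ span $M_n(\Fpbar)$. This is the notion of \cite[Def.~2.20]{Tho17}, which allows $p|n$. Irreducible subgroups are adequate if $p\ge2n+2$, by the appendix to \cite{Tho12}.

\section{Weights and lifts of discrete series type}\label{sec:types}

Let $v|p$. Identify $l_v$ with the residue field of the unramified extension of $F_{\tilde v}$ of degree $n$. By class field theory the Teichm\"uller lift $\tilde\chi_v$ is then a character of the inertia group $I_{F_{\tilde v}}$, and the type
\[\tau(\chi_v)=\tilde\chi_v\oplus\tilde\chi_v^{q_v}\oplus\dots\oplus\tilde\chi_v^{q_v^{n-1}}\]
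is independent of the identification. An irreducible smooth representation $\pi_v$ of $D_v^\times$ contains $\tilde\chi_v$ if and only if $\rec(\JL(\pi_v))$ has inertial type $\tau(\chi_v)$ \cite{BH}. If $\chi_v$ has $d$ distinct conjugates, this parameter is $\Sp_{n/d}(\tau)$ with $\dim\tau=d$.

\begin{defn}
Let $W^?(\rbar|_{G_{F_{\tilde v}}})$ be the set of $\chi_v$ for which $\rbar|_{G_{F_{\tilde v}}}$ has a discrete, potentially semistable lift of weight zero and inertial type $\tau(\chi_v)$. Put $W^?(\rbar)=\prod_{v|p}W^?(\rbar|_{G_{F_{\tilde v}}})$.
\end{defn}

For $n=2$ this is \cite[Def.~3.4]{GS} up to normalisation, the cases $d=2$ and $d=1$ being the weights of types I and II. The next lemma is the analogue of \cite[Lem.~3.3]{GS}.

\begin{lem}\label{lem:weights}
An absolutely irreducible $\rbar$ is modular of weight $\chi$ if and only if it has an automorphic lift of weight zero which is discrete at $\tilde v$ for all $v\in\Sigma$, and has inertial type $\tau(\chi_v)$ for all $v|p$. In particular $W(\rbar)\subset W^?(\rbar)$.
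\end{lem}
\begin{proof}
The module $S(U,\tilde\chi^{-1})_\m$ is finite free over $\OO$, with reduction $S(U,\chi^{-1})_\m$. It is nonzero for some $U$ exactly when there is a $\pi$, trivial at infinity, such that $r(\pi)$ lifts $\rbar$ and $\pi_v$ contains $\tilde\chi_v$ for $v|p$. Now apply base change, descent and local-global compatibility.
\end{proof}

If we give up control of the Hodge--Tate weights, such lifts are easy to find.

\begin{lem}\label{lem:large}
Suppose that $\rbar$ is modular and $\chi\in W^?(\rbar)$. Let $N$ be odd, with $N>q_v^n$ for all $v|p$, and put $n_0=(N-1)(n-1)/2$. Then $\rbar$ has an automorphic lift $r'$ with Hodge--Tate weights $\{Ni-n_0:0\le i<n\}$ at every embedding, which is discrete at $\tilde v$ for $v\in\Sigma$ and has inertial type $\tau(\chi_v)$ for $v|p$.
\end{lem}
\begin{proof}
Choose $\chi'\in W(\rbar)\subset W^?(\rbar)$. Taking the determinant of a local lift gives
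\[\det\rbar|_{I_{F_{\tilde v}}}=\chi_v^{1+q_v+\dots+q_v^{n-1}}\,\overline\epsilon^{\,-n(n-1)/2},\]
and likewise for $\chi'_v$. Hence $\chi_v/\chi'_v$ is trivial on $k_v^\times$.

Let $V$ be the representation of $\GL_n$ whose highest weight is $(N-1)/2$ times the sum of the positive roots. It is self-dual, and by Weyl's formula its character is $\prod_{\alpha>0}\sum_{|j|\le(N-1)/2}e^{j\alpha}$. So $j\alpha$ is a weight of $V$ for each root $\alpha$ and each $|j|\le(N-1)/2$. Let $W$ be a $U_p$-stable lattice in the tensor product of copies of $V$ indexed by the embeddings $F^+\to\Qpbar$.

A Teichm\"uller lift of $x\in l_v^\times$ to $D_v$ has eigenvalues lifting $x,x^{q_v},\dots,x^{q_v^{n-1}}$. For a suitable $\alpha$, the weight $j\alpha$ in one factor above $v$ and the weight $0$ in the others therefore give the character $x\mapsto x^{j(q_v-1)}$. As $N>q_v^n$, every character of $l_v^\times/k_v^\times$ has this form. Thus $\chi'^{-1}$ is a subquotient of $\tilde\chi^{-1}\otimes W$, and $S(U,\tilde\chi^{-1}\otimes W)_\m\ne0$ for some $U$ by exactness. Take $r'=r(\pi)$ for any $\pi$ contributing to this space.
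\end{proof}

\section{Lattices and families of semistable representations}\label{sec:lattices}

This section and the next are local. Let $K/\Q_p$ be finite, with residue field $k$ of degree $f$ and maximal unramified subfield $K_0$. The integer $n\ge2$ is arbitrary. By an \emph{affinoid} we mean a reduced, geometrically connected affinoid $E$-algebra $A$. Its points are the $E$-algebra maps $A\to\Qpbar$.

\begin{defn}
Two representations $\rho,\rho':G_K\to\GL_n(\Qpbar)$ are \emph{linked} if, for some finite $K'/K$, their restrictions to $G_{K'}$ are joined by a finite chain of continuous representations $G_{K'}\to\GL_n(A_i)$ over affinoids, with consecutive members sharing a specialisation. We require every specialisation to be semistable of weight zero, with Weil--Deligne representation isomorphic to $\WD(\rho|_{G_{K'}})$.
\end{defn}

A semistable $\rho$ of weight zero is linked to each conjugate $\gamma\rho\gamma^{-1}$: conjugate by $1+s(\gamma-1)$, where $s$ runs over the closed unit disc with small open discs around the zeros of the determinant removed. Our local result is the following.

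\begin{thm}\label{thm:local}
Let $\rho,\rho':G_K\to\GL_n(\Qpbar)$ be semistable of weight zero. If $\WD(\rho)$ and $\WD(\rho')$ are isomorphic and Frobenius semisimple, then $\rho$ and $\rho'$ are linked.
\end{thm}

The two representations have the same $(\varphi,N)$-module $\sD$ over $K_0\otimes E$. Choose a basis of $\sD$ in which $\varphi$ has matrix $\Phi=\diag(\phi_1,\dots,\phi_n)$ with $\phi_i\in E^\times$. Let $\sN$ be the matrix of the monodromy operator.

\subsection{Admissible lattices}
Put $\bB=B^+_\cris$ and $B_r=B_\dR^+/t^r$. These are $\Q_p$-Banach algebras. A subscript $A$ denotes $\widehat\otimes_{\Q_p}A$, and $B^+_{\dR,A}=\varprojlim B_{r,A}$. Vectors are rows. Put $\eta=(0,1,\dots,n-1)$ and $t^\eta=\diag(1,t,\dots,t^{n-1})$, and define
\[\bU_A=\{y\in\bB_A^n:\varphi(y)=y\Phi\},\qquad \bQ_A=B_{n,A}^n/B_{n,A}^nt^\eta .\]
For $g\in\GL_n(B_{n,A})$ we have a lattice $\Lambda(g)=(B^+_{\dR,A})^nt^\eta g$, and a continuous $A$-linear map $\Psi_g:\bU_A\to\bQ_A$ given by $y\mapsto yg^{-1}$.

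\begin{defn}
We call $g$, or $\Lambda(g)$, \emph{admissible} if $\Psi_g$ is surjective and its kernel is free of rank $n$ over $A$.
\end{defn}

This depends only on $\Lambda(g)$. Over a field it expresses the triviality of a modification of a vector bundle on the curve of \cite{FF}, but we will not need that language. The Banach $A$-module $\bQ_A$ has an orthonormal basis, so a surjective $\Psi_g$ has a continuous $A$-linear section. It follows that admissibility is an open condition on $g$, and that admissibility and $\ker\Psi_g$ are compatible with specialisation.

We use two standard facts. The first is the exact sequence \cite[Prop.~1.3]{CF}
\begin{equation}\label{eq:fund}
0\to\Q_pt^n\to\bB^{\varphi=p^n}\to B_n\to0.
\end{equation}
The second follows from \cite[Thm.~5.3.7]{Fon}: if $y\in(B_\cris\otimes E)^n$ has entries in $B_\dR^+\otimes E$, and $\varphi(y)\in y\GL_n(E)$, then $y\in\bB_E^n$. It gives an exact sequence
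\begin{equation}\label{eq:div}
0\to\bU_E\xrightarrow{t^n}\{y\in\bB_E^n:\varphi(y)=p^ny\Phi\}\to B_{n,E}^n .
\end{equation}
Both sequences remain exact with coefficients in $A$, as one sees using an orthonormal basis of $A$.

\begin{lem}\label{lem:period}
Suppose that $\Omega,\Omega'\in M_n(\bB_A)$ satisfy $\varphi(\Omega)=\Omega\Phi$ and $\Omega\Omega'=t^n$, and that the rows of $\Omega$ span $\Lambda(g)$. Then $g$ is admissible.
\end{lem}
\begin{proof}
As $t$ is not a zero divisor, $\Omega'\Omega=t^n$ and $\varphi(\Omega')=p^n\Phi^{-1}\Omega'$. Let $y\in\ker\Psi_g$, and write $y=a\Omega$ with $a\in(B^+_{\dR,A})^n$. Then $y\Omega'=t^na$ has entries in $\bB_A^{\varphi=p^n}$, so $a\in A^n$ by \eqref{eq:fund}. Thus the rows of $\Omega$ are a basis of the kernel.

Given $w\in(B^+_{\dR,A})^n$, use \eqref{eq:fund} to find $z\in(\bB_A^{\varphi=p^n})^n$ of the form $z=w\Omega'+t^na$. Then $z\Omega=t^n(w+a\Omega)$. By \eqref{eq:div} we have $w+a\Omega\in\bU_A$, which proves surjectivity.
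\end{proof}

\subsection{Approximation by filtrations}
Write $B_\st=B_\cris[\ell]\subset B_\dR$, with $\ell=\log[p^\flat]$ and monodromy operator $d/d\ell$. We call $g$ \emph{algebraic} if $g\exp(\ell\sN)\in\GL_n(K'\otimes_{\Q_p}A)$ for some finite $K'/K$. By Colmez's theorem \cite{Col}, $\overline K$ is dense in $B_n$. Hence the algebraic elements are dense in $\GL_n(B_{n,A})$.

\begin{lem}\label{lem:alg}
If $g$ is admissible and algebraic over $K'$, then the dual of $\ker\Psi_g$ is a continuous representation $\rho_g:G_{K'}\to\GL_n(A)$. Its specialisations are semistable of weight zero, with $(\varphi,N)$-module $K_0'\otimes_{K_0}\sD$. Every semistable $E$-representation of weight zero with $(\varphi,N)$-module $\sD$ arises in this way, with $A=E$.
\end{lem}
\begin{proof}
Put $\gamma=g\exp(\ell\sN)$. Filter $K'\otimes_{K_0}\sD\otimes_EA$ by placing the columns of $\gamma^{-1}$ in degrees $0,\dots,n-1$. The map $y\mapsto y\exp(\ell\sN)$ identifies $\bU_A$ with $\Hom_{\varphi,N}(\sD,\bB_A[\ell])$, and $\ker\Psi_g$ with the homomorphisms respecting the filtrations. The resulting Galois action on $\bU_A$ is $y\mapsto\sigma(y)\exp((\sigma\ell-\ell)\sN)$. It is continuous and $A$-linear, and $G_{K'}$ preserves $\ker\Psi_g$.

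At each point of $A$, the space $\Hom_{\varphi,N,\Fil}(\sD,B_\st\otimes E)$ is the specialisation of $\ker\Psi_g$, by the second fact above. It therefore has dimension $n$, and the filtered module is admissible by \cite[Thm.~4.3 and Thm.~A]{CF}.

Conversely, given a representation, choose $\gamma\in\GL_n(K\otimes E)$ describing its filtration, and put $g=\gamma\exp(-\ell\sN)$. The matrix of the comparison isomorphism is $\Omega\exp(\ell\sN)$, where $\Omega\in\GL_n(B_\cris\otimes E)$ satisfies $\varphi(\Omega)=\Omega\Phi$ and has rows spanning $\Lambda(g)$. Both $\Omega$ and $t^n\Omega^{-1}$ have entries in $B_\dR^+\otimes E$, hence in $\bB_E$. So Lemma \ref{lem:period} applies.
\end{proof}

Let $\cL$ be the set of admissible lattices defined over finite extensions of $E$. Let $\sim$ be the equivalence relation on $\cL$ generated by declaring all specialisations of an admissible $g$ over an affinoid to be equivalent. Neither $\cL$ nor $\sim$ depends on $K$ or on $\sN$.

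\begin{prop}\label{prop:approx}
If $g,g'\in\GL_n(B_{n,E})$ are admissible and algebraic, and $\Lambda(g)\sim\Lambda(g')$, then $\rho_g$ and $\rho_{g'}$ are linked.
\end{prop}
\begin{proof}
Let $g$ be any admissible element over $E$. By openness, for $g_0,g_1$ sufficiently close to $g$ the element $g_0+s(g_1-g_0)$ is admissible over $E\langle s\rangle$. It is algebraic if $g_0$ and $g_1$ are. So the algebraic elements near $g$ define a single linkage class $[g]$, which does not change when $E$ is enlarged. We must show that $[g]$ depends only on the equivalence class of $\Lambda(g)$.

Let $g$ be admissible over an affinoid $A$, and let $x,x'$ be points of $A$, which we may take to be $E$-rational. Choose an algebraic $h$ so close to $g$ that it is admissible, and that $\rho_{h(x)}\in[g(x)]$ and $\rho_{h(x')}\in[g(x')]$. The family $\rho_h$ shows that $[g(x)]=[g(x')]$.

It remains to treat $g,g'$ over $E$ with $\Lambda(g)=\Lambda(g')$. Then $g'=\gamma g$, where $\gamma$ preserves $\Lambda(1)$. Put $\gamma_s=1+s(\gamma-1)$. Modulo $t$, its determinant is a finite collection of polynomials in $\mathbb{C}_p[s]$, none vanishing at $0$ or $1$. Remove from the closed unit disc a finite Galois-stable set of small open discs which cover their zeros and avoid $0$ and $1$. Over the resulting affinoid $\gamma_s$ is invertible and $\Lambda(\gamma_sg)$ is constant. Hence $\gamma_sg$ is admissible, and the previous paragraph gives $[g]=[g']$.
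\end{proof}

Theorem \ref{thm:local} is therefore a consequence of the following statement, which we prove in the next section.

\begin{prop}\label{prop:conn}
Any two elements $\Lambda,\Lambda'$ of $\cL$ are equivalent.
\end{prop}

\section{Breuil--Kisin modules and connectedness}\label{sec:kisin}

We begin with two reductions. Given $z_i\in\OO^\times$, choose units $w_i\in W(\Fpbar)\otimes\OO$ with $\varphi(w_i)=z_iw_i$. Right multiplication by $\diag(w_i)$ identifies $(\cL,\sim)$ with the corresponding set for $\diag(z_i\phi_i)$. We may thus assume that no $\phi_i/\phi_j$ with $i\ne j$ is a root of unity.

Next take $\sN=0$. Moving along a short line segment, we may assume that $\Lambda$ and $\Lambda'$ are algebraic. After enlarging $K$, they come from crystalline representations of $G_K$ which have lattices with trivial reduction. We also arrange that $f\ge2$.

\subsection{Frobenius matrices}
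Let $\pi$ be a uniformiser of $K$, with Eisenstein polynomial $P(u)$ of degree $e$. For a complete local Noetherian $\OO$-algebra $R$ with finite residue field, put
\[\gS_R=(W(k)\otimes_{\Z_p}R)[[u]]=\prod_{j\in\Z/f}R[[u]],\qquad\varphi(x)_j=x_{j-1}(u^p).\]
We map $u$ to $[\pi^\flat]\in A_{\inf}=W(\OO_{\mathbb{C}_p^\flat})$. By \emph{$\varphi$-conjugation} we mean $X\mapsto\gamma^{-1}X\varphi(\gamma)$.

Put $h_i=i(i-1)/2$. Call $X\in M_n(\gS_R)$ \emph{bounded} if $X^{(i)}=P^{-h_i}\bigwedge^iX$ is integral for all $i$, and $X^{(n)}$ is a unit. For such $X$ and $1\le i\le n$, set
\[T_i(X)=\tr\bigl(X^{(i)}_{f-1}(0)\cdots X^{(i)}_0(0)\bigr),\qquad c_i=N_{K_0/\Q_p}(P(0))^{-h_i}\tr{\textstyle\bigwedge^i}\Phi^f .\]
The $T_i$ are invariant under $\varphi$-conjugation by $\GL_n(\gS_R)$. We will see below that $c_i\in\OO$ and $c_n\in\OO^\times$. Let $\cZ(R)$ be the set of bounded $X$ with $T_i(X)=c_i$ for all $i$. After inverting $p$, these equations say that $X_{f-1}(0)\cdots X_0(0)$ has the characteristic polynomial of $\Phi^f$, which has distinct roots.

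\begin{lem}\label{lem:family}
Let $X\in\cZ(R)$, and let $R\to A$ be a continuous map to an affinoid. Suppose that
\begin{enumerate}
\item $X=g_1(u-\pi)^\eta g_2$ with $g_1,g_2\in\GL_n((K\otimes A)[[u-\pi]])$, and
\item $X(0)\varphi(\kappa)=\kappa\Phi$ for some $\kappa\in\GL_n(K_0\otimes A)$.
\end{enumerate}
Then there is a unique matrix $\Xi$ of power series over $K_0\otimes A$ with $\Xi(0)=\kappa$ and $X\varphi(\Xi)=\Xi\Phi$. It converges on $|u|<1$, and its rows span an admissible lattice.
\end{lem}
\begin{proof}
Uniqueness follows by considering the lowest order term of the difference of two solutions. Put $P^*=pP/P(0)$, $\lambda=\prod_{r\ge0}\varphi^r(P^*/p)$ and $X'=(P^*)^nX^{-1}\in M_n(\gS_R)$. Define
\begin{align*}
\Xi&=\lim_r X\varphi(X)\cdots\varphi^{r-1}(X)\,\varphi^r(\kappa)\Phi^{-r},\\
\Xi'&=\lim_r\,(p^{-n}\Phi)^r\varphi^r(\kappa)^{-1}\varphi^{r-1}(X')\cdots\varphi(X')X'.
\end{align*}
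In each sequence, the difference of terms $r+1$ and $r$ is divisible by $u^{p^r}$ and has coefficients of size $O(C^r)$ for a constant $C$. So both converge on $|u|<1$, and define matrices over $\bB_A$. We have $X\varphi(\Xi)=\Xi\Phi$ and $\Xi\Xi'=\lambda^n$. In particular $\varphi(\Xi)$ is invertible at $u=\pi$. Since $[\pi^\flat]-\pi$ is a uniformiser of $B_\dR^+$, the rows of $\Xi$ span $\Lambda(g)$ with $g=g_2\varphi(\Xi)\Phi^{-1}$.

As $\mathbb{C}_p^\flat$ is algebraically closed, for each Artinian quotient $R'$ of $R$ there is $Y\in\GL_n(W(\mathbb{C}_p^\flat)\otimes R')$ with $\varphi(Y)=YX$. There are finitely many solutions for each $R'$, so we can choose them compatibly. Their entries lie in $A_{\inf}\otimes R'$. Indeed, by induction on the length of $R'$ it suffices to show that a matrix $Z$ over $\mathbb{C}_p^\flat\otimes\F$ is integral if $\varphi(Z)-ZX$ is, and this follows from $|\varphi(Z)|=|Z|^p$.

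In the same way there is $\mathfrak t\in A_{\inf}\cap W(\mathbb{C}_p^\flat)^\times$ with $\varphi(\mathfrak t)=P^*\mathfrak t$. The matrix $Y'=\mathfrak t^nY^{-1}$ satisfies $\varphi(Y')=X'Y'$, so it too is integral. Passing to the limit, we obtain $Y,Y'\in M_n(\bB_A)$.

The element $\lambda\mathfrak t$ is nonzero and lies in $\Fil^1\bB^{\varphi=p}=\Q_pt$. So $\mathfrak t$ is a unit of $B_\dR^+$, and $Y$ is invertible over $B^+_{\dR,A}$. Now apply Lemma \ref{lem:period} to $\Omega=Y\Xi$ and a scalar multiple of $\Xi'Y'$.
\end{proof}

Call $X\in\cZ(\OO)$ \emph{exact} if it satisfies (1) with $A=E$. Condition (2) is then automatic, and $\kappa$ is unique up to right multiplication by a diagonal matrix over $E$. Letting that matrix vary over a product of annuli, we see from the lemma that $X$ defines a class $[X]\in\cL/{\sim}$.

If two exact matrices are $\varphi$-conjugate by $\gamma\in\GL_n(\gS_\OO[1/p])$, they have the same class, since $\Xi$ is replaced by $\gamma^{-1}\Xi$. The class is also unchanged if we replace $(\pi,P(u),X(u))$ by $(\pi^{1/m},P(u^m),X(u^m))$, using an $m$th root of $\pi^\flat$. This operation preserves the $c_i$ and multiplies $e$ by $m$.

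Now let $\mathfrak M$ be the Breuil--Kisin module of a lattice with trivial reduction in the crystalline representation giving $\Lambda$ \cite[\S\S1.2, 1.3, 2.1]{Kis06}. It is free over $\gS_\OO$ and of finite $P$-height, and $(\mathfrak M/\varpi)[1/u]$ is the trivial \'etale $\varphi$-module. Over the open unit disc there is a $\varphi$-equivariant map from $\sD$ to $\mathfrak M$, which is an isomorphism away from the zeros of $\lambda$. It identifies the completion of $\mathfrak M[1/p]$ at $u=\pi$ with $\sum_i(u-\pi)^{-i}K[[u-\pi]]\otimes_K\Fil^i\sD_K$.

If $X$ is the matrix of Frobenius on $\mathfrak M$, then the matrix of this map solves $X\varphi(\Xi)=\Xi\Phi$, and its rows span $\Lambda$. It follows that $X$ is bounded and satisfies (1), and that $T_i(X)=c_i$. This proves the assertion about the $c_i$. We conclude that \emph{the classes of $\Lambda$ and $\Lambda'$ are represented by exact matrices whose reductions are $\varphi$-conjugate to $1$ over $\gS_\F[1/u]$.}

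\subsection{Lifting from characteristic $p$}

\begin{prop}\label{prop:tube}
After enlarging $E$, every $\Xbar\in\cZ(\F)$ has an exact lift $X\in\cZ(\OO)$. The class $[X]$ depends only on $\Xbar$.
\end{prop}
\begin{proof}
Consider the Grassmannian of lattices $\mathfrak L\subset(W(k)\otimes R)[u,1/P]^n$. Its generic fibre is a product of affine Grassmannians indexed by the embeddings $K\to E$. Let $\cM$ be the closure of the product of the Schubert varieties $\mathrm{Gr}_{\le\eta}$. By \cite[\S2.3]{Lev}, $\cM$ is normal, and its special fibre is the reduced, Cohen--Macaulay scheme $(\mathrm{Gr}_{\le e\eta})^f$.

Let $\cY\to\cM$ be the $\GL_n^f$-torsor of bases of $\mathfrak L/u\mathfrak L$. By flatness, the $i$th exterior power of the inclusion of $\mathfrak L$ in the standard lattice is divisible by $P^{h_i}$. So the $T_i$ are regular functions on $\cY$. Let $\cY_c\subset\cY$ be defined by $T_i=c_i$ for $1\le i\le n$.

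We claim that $\cY_{c,\F}$ has codimension $n$ in $\cY_\F$ and is generically reduced. A Schubert cell of $\cM_\F$ is indexed by nondecreasing sequences $\nu_j\in\Z^n$ whose partial sums are $eh_i+\delta_{ij}$, with $\delta_{ij}\ge0$ and $\delta_{nj}=0$. It has codimension $2\sum\delta_{ij}\ge2|I|$, where $I$ is the set of $i$ such that some $\delta_{ij}$ is positive. Its preimage in $\cY$ is smoothly covered by the tuples $X_j=g_ju^{\nu_j}g'_j$, with $g_j$ in a truncated positive loop group and $g'_j\in\GL_n$.

On this preimage $T_i=0$ for $i\in I$. For $i\notin I$, the matrix $u^{-eh_i}\bigwedge^iu^{\nu_j}$ reduces modulo $u$ to the projector onto the first basis vector, because $\nu_{j,i}\le e(i-1)<ei\le\nu_{j,i+1}$ when $i<n$. Hence
\[T_i=\prod_j\Delta_i(y_j),\qquad y_j=g'_jg_{j-1}(0),\]
where $\Delta_i$ is the leading principal $i\times i$ minor. The map to $\GL_n^f$ given by $(y_j)$ is smooth.

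For $J\subset\{1,\dots,n-1\}$, the equations $\Delta_i=0$ for $i\in J$ define the preimage in $\GL_n$ of an intersection of Schubert divisors. This is reduced, since Schubert varieties are compatibly Frobenius split \cite[Thm.~2.2.5]{BK}. It has codimension $|J|$, since a permutation involving $|J|$ distinct simple reflections has length at least $|J|$. So the equations $\prod_j\Delta_i(y_j)=0$ for $i\in J$ define a subscheme of $\GL_n^f$ of codimension $|J|$. At each of its generic points exactly one factor of each product vanishes, so it is generically reduced.

Take $J=\{i\notin I:\overline c_i=0\}$. Rescaling the rows of $y_0$ multiplies the $T_i$ by independent units. Each remaining equation $T_i=\overline c_i\ne0$ with $i\notin I$ therefore adds one to the codimension and preserves generic reducedness. Thus the part of $\cY_{c,\F}$ over the open cell is generically reduced of codimension $n$. The part over any other cell has codimension at least $2|I|+n-|I|>n$ in $\cY_\F$. This proves the claim.

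The columns of $\Xbar$ define a point of $\cY_c(\F)$. Let $R$ be its completed local ring. As $\cY$ is Cohen--Macaulay, the claim shows that $\varpi$ and the $T_i-c_i$ form a regular sequence. Hence $R$ is $\OO$-flat, and $R/\varpi$ is Cohen--Macaulay and reduced. In particular $R$ is integrally closed in $R[1/p]$, so $\Spec R[1/p]$ is connected.

The matrix $X(0)$ identifies $\cY_E$ with $\cM_E\times\GL_n^f$. Then $\cY_{c,E}$ is the product of $\cM_E$ with the smooth variety of tuples whose product is conjugate to $\Phi^f$. So $R[1/p]$ is normal, hence a domain, and this remains true when $E$ is enlarged. The locus lying over the open Schubert cell of $\cM_E$ is dense in $\cY_{c,E}$, so it is nonempty in $\Spec R[1/p]$. The corresponding Zariski open subspace $\mathfrak X$ of the rigid generic fibre of $R$ is thus nonempty and geometrically connected \cite[\S\S2.2--2.3]{Con}.

Choose a basis of the universal lattice over $\gS_R$ which lifts the tautological basis modulo $u$ and the columns of $\Xbar$ modulo $\m_R$. This gives $X_R\in\cZ(R)$, whose specialisations at the points of $\mathfrak X$ are exact lifts of $\Xbar$. The conditions of Lemma \ref{lem:family} hold Zariski locally on $\mathfrak X$: the first by row and column reduction, and the second by trivialising the eigenlines of $X_{f-1}(0)\cdots X_0(0)$. Any two points of $\mathfrak X$ are joined by a chain of affinoids on which they hold. So $[X_R(x)]$ is independent of $x\in\mathfrak X$.

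Finally, an arbitrary exact lift $X$ defines a point $x\in\mathfrak X$, and $X=X_R(x)(1+\varpi\gamma)$ with $\gamma\in uM_n(\gS_\OO)$. Applying Lemma \ref{lem:family} to $X_R(x)(1+s\gamma)\in\cZ(\OO[[s]])$ on the disc $|s|\le|\varpi|$ gives $[X]=[X_R(x)]$.
\end{proof}

We may now write $[\Xbar]$ for this class. It is invariant under $\varphi$-conjugation by $\GL_n(\gS_\F)$, and under $u\mapsto u^m$.

\begin{lem}\label{lem:diag}
If $\Xbar\in\cZ(\F)$ is upper or lower triangular, then its diagonal part lies in $\cZ(\F)$ and has the same class.
\end{lem}
\begin{proof}
Let $X\in\cZ(\OO)$ be an exact lift, and choose $s\in\Qpbar$ with $|\varpi|<|s|^n<1$. The conjugate of $X$ by $\diag(1,s,\dots,s^{n-1})^{\pm1}$, with the appropriate sign, is an exact lift of the diagonal part of $\Xbar$.
\end{proof}

\subsection{Diagonal matrices}
For $x\in\Q^n$ and $I\subset\{1,\dots,n\}$, write $x(I)$ for the sum of the coordinates in $I$. Let $\cP$ be the set of $x$ with $x(I)\ge h_{|I|}$ for all $I$, and equality when $|I|=n$. Let $\cF(x)$ be the collection of $I$ for which equality holds. It is a chain, because $x(I)+x(J)=x(I\cap J)+x(I\cup J)$ and $i\mapsto h_i$ is strictly convex.

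For $x=(x_j)\in\cP^f$ put $\cF(x)=\bigcap_j\cF(x_j)$. Once $e$ is sufficiently divisible, the diagonal matrix $u^{ex}$ is defined and bounded. We have $T_i(u^{ex})=1$ if $\cF(x)$ has a member of size $i$, and $T_i(u^{ex})=0$ otherwise. When $u^{ex}\in\cZ(\F)$ we write $[x]$ for its class.

\begin{lem}\label{lem:move}
Suppose that $[x]$ is defined. Let $\alpha=\mathbf e_a-\mathbf e_b$ be a root, $j\in\Z/f$ and $\beta\in\Q_{>0}$. Let $x'$ be obtained from $x$ by adding $\beta\alpha$ to $x_j$ and subtracting $p\beta\alpha$ from $x_{j+1}$. If $x'\in\cP^f$, then $\cF(x')=\cF(x)$ and $[x']=[x]$.
\end{lem}
\begin{proof}
If $I$ lies in $\cF(x)$ or in $\cF(x')$, the inequalities at $j$ and $j+1$ force $\alpha(I)=0$. This gives the first assertion.

We may assume that $ex$ and $r=e\beta$ are integral. Let $\gamma_j$ be the elementary matrix with entry $u^{-r}$ in position $(a,b)$, and let the other components of $\gamma$ be $1$. Put $\Xbar=\gamma^{-1}u^{ex}\varphi(\gamma)$. It differs from $u^{ex}$ only in the components $j$ and $j+1$, which are distinct as $f\ge2$. Their blocks indexed by $a,b$ have the form
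\[\begin{pmatrix}u^y&-u^{z-r}\\0&u^z\end{pmatrix},\qquad\begin{pmatrix}u^{y'}&u^{y'-pr}\\0&u^{z'}\end{pmatrix}.\]
The elementary divisors of the first have exponents $\{y,z\}$ or $\{y+r,z-r\}$. Those of the second have exponents $\{y',z'\}$ or $\{y'-pr,z'+pr\}$. As $x,x'\in\cP^f$, the matrix $\Xbar$ is bounded. It is triangular, so $T_i(\Xbar)=T_i(u^{ex})$, and $[\Xbar]=[x]$ by Lemma \ref{lem:diag}. On the other hand, the identity
\[\begin{pmatrix}1&u^{-r}\\0&1\end{pmatrix}=\begin{pmatrix}u^{-r}&0\\1&u^r\end{pmatrix}\begin{pmatrix}u^r&1\\-1&0\end{pmatrix}\]
shows that $\Xbar$ is $\varphi$-conjugate under $\GL_n(\gS_\F)$ to a triangular matrix with diagonal part $u^{ex'}$. So $[\Xbar]=[x']$ as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conn}]
The class of $\Lambda$ is $[\gamma^{-1}\varphi(\gamma)]$ for some $\gamma\in\GL_n(\gS_\F[1/u])$. By the Iwasawa decomposition we may take each $\gamma_j$ upper triangular, with powers of $u$ on the diagonal. By Lemma \ref{lem:diag} the class of $\Lambda$ is then $[x]$ for some $x\in\cP^f$. Similarly that of $\Lambda'$ is $[x']$. The sizes of the members of $\cF(x)$ and $\cF(x')$ are determined by the $\overline c_i$. After conjugating by a permutation matrix, both chains are therefore equal to the same chain $\cF$.

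Write $a\preceq_jb$ if every member of $\cF(x_j)$ containing $b$ contains $a$. This is a total preorder, and it determines $\cF(x_j)$. Suppose that $\cF(x_j)\ne\cF(x_{j+1})$. Then there are $a,b$ with $a\preceq_jb$ and $b\preceq_{j+1}a$, at least one relation being strict. For small $\beta$, the move of Lemma \ref{lem:move} stays in $\cP^f$ and decreases $\sum_j|\cF(x_j)|$. Repeating this, we may assume that $\cF(x_j)=\cF(x'_j)=\cF$ for all $j$.

The tuples with this property are the rational points of a convex open subset of an affine space. Its space of translations is $V^f$, where $V$ is spanned by the roots $\alpha$ with $\alpha(I)=0$ for all $I\in\cF$. The map $(v_j)\mapsto(v_j-pv_{j-1})$ is an automorphism of $V^f$. So $x'-x$ is a finite sum of moves as in Lemma \ref{lem:move}, with roots in $V$. Divide each move by a large integer $m$, and repeat the resulting sequence $m$ times. The path stays close to the segment from $x$ to $x'$, hence in $\cP^f$. Thus $[x]=[x']$.
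\end{proof}

This completes the proof of Theorem \ref{thm:local}.

\section{Proof of the main theorem}\label{sec:main}

We return to the global setting. By a \emph{local lifting ring} we mean the reduced, $\OO$-flat quotient of the framed deformation ring at a place prime to $p$. At a place above $p$ we mean Kisin's quotient for potentially semistable lifts of weight zero and a fixed inertial type. These rings are equidimensional. A characteristic zero point with Weil--Deligne representation $V$ is regular if $\Hom(V,V(1))=0$ (\cite[\S3]{Kis08}, \cite[\S3.3]{BG}). This applies if $V$ is pure, or if $V$ is a sum of copies of $\Sp_m(\psi)$ for a character $\psi$. Such a point lies on a unique irreducible component.

Global deformations are taken with values in the group $\mathcal G_n$ of \cite{CHT}, with multiplier $\epsilon^{1-n}\delta_{F/F^+}^n$. Restriction, induction and tensor products are as in \cite[\S1.1]{BGGT}.

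\begin{lem}\label{lem:discrete}
If an irreducible component of a local lifting ring contains a discrete point, then all of its pure points are discrete.
\end{lem}
\begin{proof}
Let the given point have Weil--Deligne representation $\Sp_m(\tau)$. The generic fibre of the component carries a family of Weil--Deligne representations of constant inertial type. On a dense open subset the $(m-1)$st power of the monodromy operator is nonzero, and there the family consists of unramified twists of $\Sp_m(\tau)$. The condition that the semisimplified Weil representation be an unramified twist of $\bigoplus_{i<m}\tau|\cdot|^i$ is closed, so it holds everywhere. A pure Weil--Deligne representation with this property is indecomposable.
\end{proof}

We need Thorne's minimal lifting theorem with semistable conditions at $p$. Calegari observed in \cite{Cal} that its proof extends to this setting; we recall why.

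\begin{prop}\label{prop:lifting}
Let $L$ be an imaginary CM field with $\zeta_p\notin L$, with $L/L^+$ unramified at all finite places and $4|[L^+:\Q]$. Let $S$ be a finite set of places of $L^+$ split in $L$, containing those above $p$. Let $s$ be an automorphic representation of $G_L$ of weight zero, unramified outside $S$ and of trivial inertial type above $S$, with $\overline s(G_{L(\zeta_p)})$ adequate. For $w\in S$ let $C_w$ be the component through $s|_{G_{L_{\tilde w}}}$. Let $R_L$ classify the deformations of $\overline s$ unramified outside $S$ and lying on the $C_w$. Then $R_L$ is finite over $\OO$, and all its $\Qpbar$-points are automorphic.
\end{prop}
\begin{proof}
Add to $S$ an auxiliary split place at which to make the level neat. Its component consists of the unramified lifts, so $R_L$ does not change. Let $R'$ be the deformation ring defined using the full local lifting rings $R_w$ for $w\in S$. Let $H$ be the module of weight zero forms, localised at $\overline s$, on the definite unitary group which is quasi-split at all finite places, with Iwahori level at the original places of $S$. By local-global compatibility $H$ is an $R'$-module, and $s$ is in its support.

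Apply the patching construction of \cite[\S6]{Tho12}, with the Taylor--Wiles primes of \cite[\S7]{Tho17}. Above $p$ it uses only this compatibility and the dimension of $R_w$, which is the same as in the crystalline case \cite[Thm.~3.3.4]{Kis08}. It gives a power series ring $R_\infty$ over $\widehat\bigotimes_wR_w$, a surjection $R_\infty\to R'$, a maximal Cohen--Macaulay $R_\infty$-module $H_\infty$, and an ideal $\mathfrak a\subset\ker(R_\infty\to R')$ with $H_\infty/\mathfrak a\cong H$.

The support of $H_\infty$ is a union of components and contains $s$. So it contains the unique component through $s$, which is the one defined by the $C_w$. Hence $\Spec R_L$ lies in the support of $H$, and both assertions follow.
\end{proof}

We next construct the auxiliary representations for the tensor product trick. The argument for adequacy is that of \cite[Lem.~A.3.1]{BGGa}.

\begin{lem}\label{lem:theta}
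Suppose that $\rbar(G_{F(\zeta_p)})$ is adequate, and put $F_1=\overline F^{\ker\rbar}(\zeta_p)$. Let $N$ be a prime not dividing $2p[F_1:F]$, and put $n_0=(N-1)(n-1)/2$. There are a cyclic CM extension $M/F$ of degree $N$, inert above $p$, and de Rham characters $\theta,\theta'$ of $G_M$ with the following properties. Here $\Theta,\Theta'$ denote their inductions to $G_F$.
\begin{enumerate}
\item $\theta\theta^c=\theta'\theta'^c=\epsilon^{n-nN}$ and $\overline\theta=\overline{\theta'}$.
\item At every embedding, $\Theta$ has Hodge--Tate weights $\{nj:0\le j<N\}$, and $\Theta'$ has Hodge--Tate weights $\{j+n_0:0\le j<N\}$.
\item $(\rbar\otimes\overline\Theta)(G_{F(\zeta_p)})$ is adequate.
\end{enumerate}
\end{lem}
\begin{proof}
The Grunwald--Wang theorem gives a cyclic extension $M^+/F^+$ of degree $N$, inert above $p$. It is totally real as $N$ is odd. Put $M=FM^+$; it is linearly disjoint from $F_1$ over $F$. Choose a place $w\nmid2p$ of $M$ which is completely split over $F^+$ and unramified in $MF_1$.

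Both sets in (2) are stable under $x\mapsto n(N-1)-x$. So \cite[Lem.~A.2.5]{BGGT} gives characters with these weights and with $\theta\theta^c=\theta'\theta'^c=\epsilon^{n-nN}$. It also allows us to make $\theta$ of order two on inertia at $w$, and unramified at the other conjugates of $w$ over $F$. Multiplying $\theta'$ by the Teichm\"uller lift of $\overline\theta/\overline{\theta'}$ gives (1).

The conjugates of $\overline\theta$ are distinct on $G_{MF_1}$, so $\overline\Theta|_{G_{F_1}}$ is irreducible. Let $\Gamma$ be the image of $G_{F(\zeta_p)}$ under $\rbar\times\overline\Theta$. The kernel $\Gamma_0$ of its projection to $H=\rbar(G_{F(\zeta_p)})$ has order prime to $p$, and acts irreducibly through $\overline\Theta$. By inflation-restriction,
\[H^1(\Gamma,\Fpbar)=H^1(H,\Fpbar)=0,\qquad H^1(\Gamma,M_{nN}/\Fpbar)=H^1(H,M_n/\Fpbar)=0.\]
The same vanishing holds for the image of $\Gamma$ in $\GL_{nN}$, as inflation is injective. The elements of $\Gamma$ above a semisimple $h\in H$ have order prime to $p$, and their images span $h\otimes M_N$. This proves (3).
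\end{proof}

\begin{thm}\label{thm:main}
Let $p>2$ and $n\ge2$, and let $G$ be as in section \ref{sec:notation}. Suppose that $\rbar:G_F\to\GL_n(\Fpbar)$ is modular, that $\zeta_p\notin F$, and that $\rbar(G_{F(\zeta_p)})$ is adequate. Then $W(\rbar)=W^?(\rbar)$.
\end{thm}
\begin{proof}
One inclusion is Lemma \ref{lem:weights}. Let $\chi\in W^?(\rbar)$. For $v|p$ choose a discrete lift $\rho_v$ of $\rbar|_{G_{F_{\tilde v}}}$ of weight zero and type $\tau(\chi_v)$. Choose a large prime $N$, and let $r'$, $\Theta$ and $\Theta'$ be given by Lemmas \ref{lem:large} and \ref{lem:theta}.

Let $S\supset\Sigma$ be a finite set of finite places of $F^+$, outside which $F/F^+$, $r'$, $\Theta$ and $\Theta'$ are unramified. For $v|p$ let $C_v$ be the component through $\rho_v$. For the other $v\in S$ let $C_v$ be a component through the restriction of $r'$; at a nonsplit place we use $\mathcal G_n$-valued lifts. Let $R$ classify the deformations of $\rbar$ unramified outside $S$ and lying on the $C_v$. The representation $\rbar$ is odd, and our hypotheses give $H^0(G_{F^+},\operatorname{ad}\rbar(1))=0$. Hence $\dim R\ge1$ by \cite[Thm.~B and \S5.1]{BG}.

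Put $s=r'\otimes\Theta'=\Ind(r'|_{G_M}\otimes\theta')$. Its Hodge--Tate weights are the integers $Ni+j$, and those of $\rho_v\otimes\Theta$ are the integers $i+nj$, for $0\le i<n$ and $0\le j<N$. So both have weight zero in dimension $nN$. The representation $s$ is irreducible, and it is automorphic by cyclic base change and automorphic induction, as in the proof of \cite[Prop.~4.1.1]{BGGT}.

We claim that for $v\in S$ and every sufficiently large finite $K/F_v^+$, the map $\rho\mapsto(\rho\otimes\Theta)|_{G_K}$ takes $C_v$ into the unique component through $s|_{G_K}$.

Suppose first that $v\nmid p$. We may assume that $\Theta$ and $\Theta'$ are unramified over $K$. The unramified lifts of $\overline\Theta|_{G_K}$ form a formally smooth space. Its product with $C_v$ is irreducible, and the image of this product under the tensor product map contains $s|_{G_K}$. The claim follows.

Now let $v|p$. The Weil--Deligne representations of $\Theta$ and $\Theta'$ at $\tilde v$ are induced from characters, because $\tilde v$ is inert in $M$. Such representations become scalar over a finite extension, as do irreducible representations of the Weil group. So over a large $K$ we have
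\[\WD(\rho_v\otimes\Theta)\cong\Sp_m(\psi)^{\oplus dN},\qquad\WD(s)\cong\Sp_m(\psi')^{\oplus dN},\]
where $d$ is the number of conjugates of $\chi_v$, $m=n/d$, and $\psi,\psi'$ are unramified characters. The two representations have the same Hodge--Tate weights, so $\xi=\psi/\psi'$ takes unit values and extends to $G_K$.

By Theorem \ref{thm:local}, $\rho_v\otimes\Theta$ is linked to $s\otimes\xi$. Enlarging $K$, we may assume that $\xi\equiv1\bmod p$. Then $s\otimes\xi$ is joined to $s$ by a family of unramified twists over a disc. Enlarge $K$ again, so that each of these finitely many families takes values in $1+pM_{nN}(A^\circ)$, where $A^\circ$ denotes the power-bounded elements of its affinoid $A$. Each family then maps the connected scheme $\Spec A$ to the regular locus of the generic fibre of the semistable lifting ring of the trivial representation. So $(\rho_v\otimes\Theta)|_{G_K}$ lies on the component through $s|_{G_K}$, and on no other. As $C_v$ is irreducible, this proves the claim.

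By \cite[Lem.~4.1.2]{CHT}, choose a totally real solvable Galois extension $L^+/F^+$ of degree divisible by $4$, such that $L=FL^+$ is linearly disjoint over $F$ from the field cut out by $\rbar$, $\overline\Theta$ and $\overline\epsilon$. We take its completions above $S$ so large that the claim holds, that these places split in $L$, and that $s$ has trivial inertial type at them. Proposition \ref{prop:lifting} then applies to $s|_{G_L}$.

By the claim, tensoring with $\Theta$ and restricting to $L$ defines a homomorphism $R_L\to R$. It is finite by \cite[Lem.~1.2.3]{BGGT}. Thus $R$ is finite over $\OO$. Since $\dim R\ge1$, it has a $\Qpbar$-point $r$, and $(r\otimes\Theta)|_{G_L}$ is automorphic.

By solvable descent, $\Ind(r|_{G_M}\otimes\theta)$ is automorphic. Hence so are $r|_{G_M}\otimes\theta$, $r|_{G_M}$ and finally $r$ \cite[Lemmas 2.2.1, 2.2.2 and 2.2.4]{BGGT}. By construction $r$ has weight zero, and type $\tau(\chi_v)$ for $v|p$. It is pure at every place, and for $v\in\Sigma$ the component $C_v$ contains a discrete point. So $r$ is discrete at these places by Lemma \ref{lem:discrete}. Lemma \ref{lem:weights} now gives $\chi\in W(\rbar)$.
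\end{proof}

\end{document}
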